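\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}} \newcommand{\al}{\alpha} \newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda} \newcommand{\Om}{\Omega} \newcommand{\Si}{\Sigma}
\newcommand{\ep}{\varepsilon} \newcommand{\dl}{\delta} \newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\Op}{\operatorname{Op}}
\newcommand{\cE}{{\cal E}} \newcommand{\cB}{{\cal B}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}.}
\begin{document}

\begin{center}{\large\bf The Two-Term Weyl Law for Truncated\\[1ex] Wiener-Hopf Operators in Several Dimensions}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{1. Introduction and statement of results}

Widom \cite{W3} showed that when the symbol of a Wiener-Hopf operator on $(0,\al)$ has two simple real zeros, the Kac-Achieser formula for its determinant acquires a factor that oscillates with $\al$. For a real symbol this factor records the eigenvalues as they cross zero. In dimension $d\ge2$ a real symbol that changes sign vanishes on a hypersurface, and the corresponding problem is to count eigenvalues with an error smaller than the area of the boundary. We solve this problem under the kind of dynamical hypothesis that appears in Ivrii's theorem on Weyl's conjecture. We also verify the hypothesis for polytopes, for analytic convex bodies and for generic convex bodies, when the level surface of the symbol is strictly convex.

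Let $\La\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain with outer normal $\nu$. Let $a(\xi)=\int e^{-ix\cdot\xi}k(x)\,dx$ be a real Schwartz function and $A=a(D)$ convolution by $k$. With $\chi$ the characteristic function of $\al\La$, put
\[W_\al=\chi A\chi .\]
Then $I-W_\al/z$ is the truncated Wiener-Hopf operator with symbol $1-a/z$.

We begin with the regular case, when $z$ is off the segment $[\inf a,\sup a]$. If $k_z$ is the inverse Fourier transform of $\log(1-a/z)$, the formula of Kac and Widom \cite{K,W1} is
\begin{equation}\log\det(I-W_\al/z)=\Big({\al\over2\pi}\Big)^d|\La|\int\log(1-a/z)\,d\xi+\al^{d-1}\,\cE(z)+o(\al^{d-1}),\label{kac}\end{equation}
\[\cE(z)={1\over4}\int_{\pa\La}\int_{\R^d}|x\cdot\nu|\,k_z(x)\,k_z(-x)\,dx\,dS.\]

We are concerned with real $z=\la$ on the segment. We take $\la>0$, since negative values are reached by changing the sign of $a$. Write
\[v=\nabla a,\qquad \Si=\{a=\la\},\qquad V(\la)=(2\pi)^{-d}\,|\La|\;|\{a>\la\}|,\]
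and call $\la>0$ {\it regular} if $v\ne0$ on $\Si$. Let $N_\al(\la)$ be the number of eigenvalues of $W_\al$ greater than $\la$. The first result needs no dynamical hypothesis.

\st{Theorem 1} {\it The limit
\[B(\la)={1\over\pi}\lim_{\dl\downarrow0}{\rm Im}\;\cE(\la+i\dl)\]
exists and is continuous on the set of regular values. Uniformly on compact subsets of this set,
\[N_\al(\la)=\al^d\,V(\la)+O(\al^{d-1}).\]
If $\la$ is regular, $\dl\to0$ and $\al\dl\to\infty$, then
\[{1\over2\dl}\int_{\la-\dl}^{\la+\dl}\big(N_\al(\la')-\al^d\,V(\la')\big)\,d\la'=\al^{d-1}B(\la)+o(\al^{d-1}).\]}

Whether the average can be removed depends on a billiard. Call a point of $\pa\La$ {\it good} if $\nu$ exists there and is continuous there, relative to the set on which it is defined. Almost all boundary points are good if $\La$ is piecewise $C^1$, or is any convex body. Assume that almost all are, and give $\La\times\Si$ the measure
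\[d\mu=(2\pi)^{-d}\,dx\,dS(\xi)/|v(\xi)|.\]
A {\it trajectory} moves in $\La$ with constant momentum $\xi\in\Si$ and velocity $v(\xi)$. On arriving at $x\in\pa\La$ it continues with any momentum $\xi^*\in\Si$ such that $\xi^*-\xi$ is parallel to $\nu(x)$ and $v(\xi^*)\cdot\nu(x)<0$. There may be several choices, so the billiard may branch.

The {\it flux measure} on $\pa\La\times\Si$ is $|v\cdot\nu|\,dS(x)\,dS(\xi)/|v|$. Passing from one end of a chord to the other preserves it. So does each branch of the reflection, because on each branch it equals $dS(x)\,d\xi'$, where $\xi'$ is the component of $\xi$ orthogonal to $\nu(x)$. From this and Sard's theorem we get the following. For almost every starting point, all reflections of finite order occur at good points and on lines $\xi+\R\nu$ that meet $\Si$ only transversally. In particular each of them offers finitely many choices. Our hypotheses are these.

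\medskip
(H1) The points that lie on a periodic trajectory form a $\mu$-null set.

(H2) The points that lie on a trajectory with infinitely many reflections in finite time form a $\mu$-null set.
\medskip

\noindent They are the nonperiodicity and nonblocking conditions of \cite{SV}. If $\Si$ is a sphere the billiard is the ordinary one. The main result is

\st{Theorem 2} {\it Suppose that almost every point of $\pa\La$ is good, that $\la$ is regular, and that {\rm (H1)} and {\rm (H2)} hold. Then
\begin{equation}N_\al(\la)=\al^d\,V(\la)+\al^{d-1}B(\la)+o(\al^{d-1}).\label{weyl}\end{equation}}

\st{Theorem 3} {\it Suppose $\la$ is regular and $\{a\ge\la\}$ is a strictly convex body. Then {\rm (H2)} holds. Moreover {\rm (H1)}, and therefore {\rm (\ref{weyl})}, holds in each of the following cases.

{\rm (a)} $\La$ is a polytope, not necessarily convex.

{\rm (b)} $\La$ is convex, and $\pa\La$ and $\Si$ are real-analytic.

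{\rm (c)} $\La$ belongs to a certain dense $G_\dl$ set in the space of convex bodies with the Hausdorff metric.}

\medskip
The determinant vanishes at each eigenvalue, so (\ref{kac}) cannot hold at every real point. It does hold in the mean, and with no oscillating factor.

\st{Theorem 4} {\it Suppose the hypotheses of Theorem 2 hold for almost every $\la$ in an open interval of regular values. Then
\[\al^{1-d}\Big[\log|\det(I-W_\al/\la)|-\Big({\al\over2\pi}\Big)^d|\La|\int\log|1-a/\la|\,d\xi\Big]\;\longrightarrow\;{\rm Re}\;\cE(\la+i0)\]
in $L^p(d\la)$ on each compact subinterval, for every $p<\infty$.}

\medskip
Two-term formulas for $\tr f(W_\al)$ go back to Kac and Widom, and for smooth $f$ and smooth $\La$ there is a complete expansion \cite{W2}. Sobolev \cite{S2} extended the two-term formula to piecewise smooth domains and to $f$ with singularities like $|E-\la|^\gamma$, $\gamma>0$. Theorem 2 is the case of a jump of $f$, which to our knowledge has been open, and Theorem 4 is the case of a logarithm. When the {\it symbol} has a jump the second term has order $\al^{d-1}\log\al$ and no billiard enters; see \cite{S1,KL}. For singular symbols in one dimension see \cite{BW,Ko,W3}.

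For differential operators the sharp remainder is due to Seeley \cite{Se}. The two-term law is due to Duistermaat and Guillemin \cite{DG} when there is no boundary, and to Ivrii \cite{I1} and Melrose \cite{M} when there is. Safarov and Vassiliev \cite{SV} treat branching billiards, and Ivrii \cite{I3} the fractional Laplacian. Even for the Laplacian, the forms of this law known to us need more than continuity of the normal on the smooth parts of the boundary. On rougher domains the known two-term results are for Riesz means \cite{FG,FL}. We do not know whether Theorem 2 holds for every Lipschitz domain. Nor do we decide when (H1) holds in general; for a sphere $\Si$ that is Ivrii's conjecture.

The proofs construct no reflected wave. A wave packet that avoids the boundary for a long time in {\it one} time direction has almost the free spectral measure, a device that we take from the work of Seeley and Ivrii (see \cite{I2}). This gives Theorem 1. For Theorem 2 we add a small positive or negative perturbation near the boundary. Its coupling constant is chosen, by the averaging argument of Wegner \cite{We}, so that eigenfunctions do not concentrate there. Commuting with tangential translations then gives a conservation law for the limiting phase space density, in the spirit of \cite{GL}. This law excludes clusters of eigenvalues, and monotonicity removes the perturbation.

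\head{2. Proof of Theorem 1}

Fix compact intervals $I_0$ and $I$ of regular values, with $I_0$ in the interior of $I$. Put
\[\Om=\al\La,\qquad \rho(x)={\rm dist}(x,\pa\Om),\qquad m=(1+\rho)^{-d-20}.\]
With the next section in mind we work with the operators
\[H_s=W_\al+sY,\qquad Y=\chi AmA\chi,\qquad |s|\le1,\]
on $L^2(\R^d)$. Here $Y\ge0$ and $\tr Y=O(\al^{d-1})$. We write $\|\cdot\|_2$ for the Hilbert-Schmidt norm, $\br{x}=(1+|x|^2)^{1/2}$, and $M$ for an exponent that may be taken arbitrarily large. The first lemma is classical except for the roughness of $\La$.

\st{Lemma 1} {\it If $f$ is smooth on $[\inf a,\sup a]$ and $f(0)=0$, then
\[\al^{1-d}\,\tr\,[f(W_\al)-\chi f(A)\chi]\]
is bounded by $C\max|f''|$ and has a limit $\cB(f)$. For $f(E)=\log(1-E/z)$ the limit is $\cE(z)$.}

\st{Proof} Let $u_j$ be an orthonormal basis of $L^2(\Om)$ consisting of eigenfunctions of $W_\al$. The spectral measure of $A$ in the state $u_j$ has the eigenvalue as its mean and $\|(1-\chi)Au_j\|^2$ as its variance. So, as in \cite{LS}, the trace is at most ${1\over2}\max|f''|\,\|(1-\chi)A\chi\|_2^2$, and this norm squared is $O(\al^{d-1})$.

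It therefore suffices to find the limit for $f(E)=E^n$. Then the trace is
\[-\int k(y_1)k(y_2-y_1)\cdots k(-y_{n-1})\;\big|\{x\in\Om:\ x+y_j\notin\Om\mbox{ for some }j\}\big|\,dy.\]
The volume here is at most $C\al^{d-1}\sum|y_j|$. In a patch where $\pa\La$ is a graph, the set lies between the graph and the envelope of its translates. By Rademacher's theorem the volume divided by $\al^{d-1}$ tends to $\int_{\pa\La}\max(0,\nu\cdot y_1,\dots,\nu\cdot y_{n-1})\,dS$. Kac's identity \cite{K} turns the resulting series for $\cB(\log(1-E/z))$ into $\cE(z)$ when $z$ is large. Both sides are analytic off the segment. $\Box$

\medskip
Given a small $\eta$ and a large $R_0$, use a regularized distance function to write
\[\chi=\psi_0^2+\sum_R\psi_R^2+\theta^2 .\]
Here $R$ runs over those numbers $2^{-j}\eta\al$, $j\ge0$, that are at least $R_0$. The function $\psi_R$ is supported in $\{x\in\Om:R\le\rho\le CR\}$ and satisfies $|\pa^\gamma\psi_R|\le C_\gamma R^{-|\gamma|}$. The function $\psi_0$ is supported in $\{\rho\le CR_0\}$. Finally $\theta$ stands for $\theta(x/\al)$, where $\theta\in C_c^\infty(\La)$ depends only on $\eta$ and vanishes within distance $\eta$ of $\pa\La$. Define
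\[r_\psi(\la)=\al^{1-d}\,\tr\psi\,[1_{(\la,\infty)}(H_s)-1_{(\la,\infty)}(A)]\,\psi,\qquad r=r_\chi=r_{\psi_0}+\sum_R r_{\psi_R}+r_\theta.\]
For $s=0$ we have $r(\la)=\al^{1-d}(N_\al(\la)-\al^dV(\la))$.

\st{Lemma 2} {\it The following hold for large $\al$, uniformly for $\la\in I$ and $|s|\le1$.

{\rm (a)} $\sum_R|r_{\psi_R}(\la)|\le C\,(R_0^{-1/6}+\omega(\eta))$, where $\omega(\eta)\to0$ as $\eta\to0$.

{\rm (b)} $|r_\theta(\la)|\le C_\theta$.

{\rm (c)} There is a $t_0>0$, depending on $\theta$, such that if $g$ is a Schwartz function with $\hat g$ supported in $[-t_0,t_0]$, then
\[\int_I r_\theta(\la')\;\al\,g(\al(\la'-\la))\,d\la'\to0,\]
uniformly for $\la$ in compact subsets of the interior of $I$.}

\st{Proof} Let $\psi$ be one of the $\psi_R$, or else $\theta$, in which case we put $R=\eta\al$. Let $\ell=R^{2/3}$. Fix a real smooth $\phi$ supported in the unit ball with $\int\phi^2=1$, and put
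\[\phi_{x,\xi}(y)=\psi(y)\,\ell^{-d/2}\phi\big((y-x)/\ell\big)\,e^{i\xi\cdot y},\qquad u=A\phi_{x,\xi}.\]
Only those $x$ within $\ell$ of the support of $\psi$ matter, and they form a set of measure $O(\al^{d-1}R)$.

In the Fourier integral for $e^{-itA}u$ substitute $\xi+\zeta/\ell$ for the variable. For $|t|\le\ell^2$ the function
\[a(\xi+\zeta/\ell)\,\exp\big\{-it\,[a(\xi+\zeta/\ell)-a(\xi)-v(\xi)\cdot\zeta/\ell]\big\}\]
and each of its $\zeta$-derivatives is bounded by $\br{\xi}^{-M}$ times a polynomial in $|\zeta|$. Hence
\begin{equation}|e^{-itA}u(y)|\le C\,\br{\xi}^{-M}\,\ell^{-d/2}\,\br{(y-x-tv(\xi))/\ell}^{-M},\qquad |t|\le R^{4/3},\label{packet}\end{equation}
and the same holds for $Ae^{-itA}u$.

Let $\sigma$ and $\sigma_0$ be the spectral measures of $H_s$ and $A$ in the state $u$. We have $(2\pi)^{-d}\iint(\,\cdot\,,\phi_{x,\xi})\,\phi_{x,\xi}\,dx\,d\xi=\psi^2$. Also, by (\ref{packet}), $H_s\phi_{x,\xi}=\chi(1+sAm)u$ differs from $u$ in norm by $O(\br{\xi}^{-M}R^{-20})$. So if $F(E)=E^2G(E)$ with $G$ bounded,
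\begin{equation}\tr\psi[F(H_s)-F(A)]\psi=(2\pi)^{-d}\iint\Big(\int G\,d(\sigma-\sigma_0)\Big)dx\,d\xi+O(\al^{d-1}R^{-19}\|G\|_\infty).\label{trace}\end{equation}

Call $\tau\in[cR,R^{4/3}]$ {\it admissible} for $(x,\xi)$ if $x+tv(\xi)$ stays in $\Om$, at distance at least $cR$ from the boundary, either for all $0\le t\le\tau$ or for all $-\tau\le t\le0$. Here $c$ is a small constant, and $\tau=cR$ is always admissible. On that time interval $\|(H_s-A)e^{-itA}u\|\le C\br{\xi}^{-M}R^{-20}$ by (\ref{packet}). Duhamel's formula then gives
\begin{equation}|\hat\sigma(t)-\hat\sigma_0(t)|\le C\,\br{\xi}^{-M}R^{-18},\qquad |t|\le\tau.\label{duh}\end{equation}
This holds for both signs of $t$ because the measures are real.

Take $G(E)=E^{-2}1_{(\la,\infty)}(E)$. There are functions $G_\pm$ with Fourier transforms supported in $[-\tau,\tau]$ and $\|\hat G_\pm\|_{L^1}\le C\tau$ such that, on the spectra,
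\[G_-\le G\le G_+,\qquad G_+-G_-\le C\,\br{\tau(E-\la)}^{-4}.\]
To construct them, convolve $G$ with a band-limited approximate identity of width $1/\tau$ whose higher moments vanish. Then add and subtract a band-limited function comparable to $\br{\tau(E-\la)}^{-4}$.

The Fourier transform of $u$ satisfies $|\hat u(\zeta)|^2\le C\br{\xi}^{-M}\ell^d\br{\ell(\zeta-\xi)}^{-M}$. Since $\la$ is regular, the integral of $\br{\tau(a-\la)}^{-2}$ over any ball of radius $1/\ell$ is $O(\ell^{1-d}/\tau)$. These facts and $\tau\ge\ell$ bound $\int(G_+-G_-)\,d\sigma_0$. Applying (\ref{duh}) to $G_\pm$, we obtain
\begin{equation}\Big|\int G\,d(\sigma-\sigma_0)\Big|\le C\,\br{\xi}^{-M}\Big[{1\over\tau}\;\ell\,\br{\ell(a(\xi)-\la)}^{-2}+R^{-16}\Big].\label{taub}\end{equation}
The integral over $\xi$ of $\br{\xi}^{-M}\ell\br{\ell(a(\xi)-\la)}^{-2}$ is bounded. With $\psi=\theta$ and $\tau=cR$ this proves (b).

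For (c) use (\ref{trace}) with $F(E)=\int_I1_{(\la',\infty)}(E)\,\al g(\al(\la'-\la))\,d\la'$. On the spectra, $G=F/E^2$ agrees to within $O(\al^{-M})$ with a fixed function in $C_c^\infty$ multiplied by $g_1(\al(E-\la))$, where $g_1(E)=\int_{-\infty}^Eg$. So it agrees to the same accuracy with a function whose Fourier transform is supported in $[-2t_0\al,2t_0\al]$ and has $L^1$ norm $O(\al)$. If $2t_0\al\le cR$ we may apply (\ref{duh}), and (c) follows.

For (a) we need a better $\tau$. Let $T(y,v)$ be the length of the largest interval of times $t$, containing $0$, on which $y+tv\in\Om$. Because $\La$ is Lipschitz there are finitely many unit vectors, and an $\eta_0>0$, with the following property. For each point of $\pa\Om$ one of the vectors, $e$, is such that $y+\beta e\in\Om$ and $\rho(y+\beta e)\ge c\beta$ whenever $y\in\Om$ is within $\eta_0\al$ of that point and $0\le\beta\le\eta_0\al$.

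Use the vector $e$ belonging to a boundary point nearest to $x$. Suppose $\xi$ is within $R^{-1/2}$ of $\Si$, and let $\xi_0$ be the nearest point of $\Si$. Then
\[\tau=\min\Big\{R^{4/3},\ c\al,\ \tfrac12\,T\big(x-\tfrac14Re,\;v(\xi_0)\big)\Big\}\]
is admissible. Indeed, in one time direction $x-{1\over4}Re+tv(\xi_0)$ stays in $\Om$, so $\rho(x+tv(\xi_0))\ge cR$. Replacing $v(\xi_0)$ by $v(\xi)$ moves the point by only $O(R^{5/6})$.

For the remaining $\xi$ take $\tau=cR$. The integral of $\br{\xi}^{-M}\ell\br{\ell(a(\xi)-\la)}^{-2}$ over these $\xi$ is $O(R^{-1/6})$. Now (\ref{trace}) and (\ref{taub}) give
\[|r_{\psi_R}(\la)|\le C\Big[R^{-1/6}+{R\over\al}+\al^{1-d}\int_\Si\int_{y\in\Om,\ R/4\le\rho(y)\le CR}{dy\over T(y,v(\xi_0))}\;dS(\xi_0)\Big].\]
Sum over $R$ and rescale. With $T$ now referring to $\La$, it remains to show that
\[Q_\eta(v)=\int_{y\in\La,\ {\rm dist}(y,\pa\La)<\eta}{dy\over T(y,v)}\]
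tends to $0$ with $\eta$, uniformly for $|v|=1$.

Integrating along chords shows that $\int_\La dy/T(y,v)={1\over2}\int_{\pa\La}|v\cdot\nu|\,dS$, which is finite and continuous in $v$. The part of this integral where ${\rm dist}(y,\pa\La)\ge\eta$ is also continuous in $v$. For the integrand is bounded there, and for a given $v$ and almost every $y$ the chord meets $\pa\La$ transversally at points with a tangent plane, so that $T(y,\cdot)$ is continuous at $v$. Thus $Q_\eta$ is continuous and decreases to $0$. Dini's theorem gives the uniformity. $\Box$

\st{Lemma 3} {\it Fix $R_0$. Then $r_{\psi_0}$ is bounded on $I$, uniformly in $|s|\le1$ and $\al$. For every $\ep>0$ there are $\dl,s_0>0$ such that, for large $\al$,
\[|r_{\psi_0}(\la)-r_{\psi_0}(\la')|\le\ep\qquad(\la,\la'\in I,\ \ |\la-\la'|\le\dl,\ \ |s|\le s_0).\]}

\st{Proof} The first statement holds because $\|H_s\psi_0\|_2^2$ and $\|A\psi_0\|_2^2$ are $O(\al^{d-1})$. The term of $r_{\psi_0}$ containing $A$ is uniformly Lipschitz in $\la$. So for the second statement we need only show that $\al^{1-d}\tr\psi_0f(H_s)\psi_0$ is small for a smooth $f$ with $0\le f\le1$ and sufficiently short support near $I$. Since $f(H_s)-f(H_0)$ has trace norm at most $C_f|s|\al^{d-1}$, we may take $s=0$.

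Let $U$ be a ball about the origin whose radius is a large multiple of $R_0$. Then $\psi_0^2\le C\int_{\pa\Om}1_{y+U}\,dS(y)$. At a point $y\in\pa\La$ with a tangent plane, the translate of $H_0$ by $-\al y$ converges strongly to the compression $H_\nu$ of $A$ to a half-space. The translate of $H_0$, multiplied on the right by $1_U$, converges in Hilbert-Schmidt norm. Writing $f(E)=E^2G(E)$ and using bounded convergence, we get
\[\limsup\ \al^{1-d}\tr\psi_0f(H_0)\psi_0\le C\int_{\pa\La}\tr 1_Uf(H_\nu)1_U\;dS.\]
The right side is the integral of $f$ against a locally finite measure on $(0,\infty)$. It is enough to see that this measure has no atoms, and hence enough to see that $H_\nu$ has no positive eigenvalue.

After a Fourier transform in the tangential variables this becomes a statement on the half-line, and we use the argument of \cite{HW}. Let $u$ be an eigenfunction there, with eigenvalue $\la$. Then $(a-\la)|\hat u|^2$ is a real function in the Hardy class $H^1$ of a half-plane, so it vanishes. Since $\hat u\ne0$ almost everywhere, $a=\la$ on a whole line, which is impossible. $\Box$

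\medskip
Parts (b) and (c) of Lemma 2 imply that for compactly supported $g\in L^1$,
\begin{equation}\int r_\theta(\la+\dl E)\,g(E)\,dE\to0\quad\mbox{uniformly on $I_0$, if $\dl$ is small and }\al\dl\to\infty.\label{mean}\end{equation}
The reason is that convolution with a band-limited approximate identity of width $1/\al$ changes $\dl^{-1}g(\cdot/\dl)$ by $o(1)$ in $L^1$.

\st{Lemma 4} {\it There is a continuous function $B$ on $I_0$ with the following property. For each $\ep>0$ there are $\theta$ and $s_0>0$ such that, for large $\al$,
\[|r(\la)-r_\theta(\la)-B(\la)|\le\ep\qquad(\la\in I_0,\ |s|\le s_0).\]}

\st{Proof} Choose $R_0$ and $\eta$ so that the sum in Lemma 2(a) is at most $\ep$. Then take $\dl$ from Lemma 3. Fix a smooth probability density $g$ on $[-1,1]$ and any $\dl'\le\dl$. For small $s$, the number $(r-r_\theta)(\la)$ is within $3\ep$ of $\int(r-r_\theta)(\la+\dl'E)\,g(E)\,dE$.

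By (\ref{mean}) the contribution of $r_\theta$ to this integral tends to $0$. The contribution of $r$ is $\al^{1-d}\tr[f(H_s)-\chi f(A)\chi]$, where $f=f_{\la,\dl'}$ is a smoothed step at $\la$. By Lemma 1 this is within $\ep$ of $\cB(f_{\la,\dl'})$ when $\al$ is large and $s$ is small, uniformly in $\la$. So $|r-r_\theta-\cB(f_{\la,\dl'})|\le5\ep$.

With $s=0$ this shows that the continuous functions $\cB(f_{\la,\dl'})$ of $\la$ converge uniformly as $\dl'\to0$. Their limit $B$ has the stated property, with $15\ep$ in place of $\ep$. $\Box$

\st{Proof of Theorem 1} Lemmas 2 and 3 show that $r$ is bounded on $I$, uniformly for $|s|\le1$. Lemma 4 and (\ref{mean}) give the statement about averages. They also give $\cB(f)=\int f'B$ whenever $f'$ is supported in $I_0$.

To identify $B$, let $\zeta$ be smooth, supported in $I_0$ and equal to $1$ near $\la$. Split the derivative $1/(E-z)$ of $\log(1-E/z)$ by means of $\zeta$. This gives
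\begin{equation}\cE(z)=\int{\zeta(E)B(E)\over E-z}\,dE+\cB(f_z),\qquad f_z(E)=\int_0^E{1-\zeta(E')\over E'-z}\,dE'.\label{split}\end{equation}
The last term is continuous up to $z=\la$ and is real there. Hence ${\rm Im}\,\cE(\la+i0)=\pi B(\la)$. $\Box$

\head{3. Proof of Theorem 2}

Let $\la$ be interior to $I_0$. Given $\ep$, take $\theta$ and $s_0$ from Lemma 4. We shall find $s=s(\al)$ in $[0,s_0]$, and another in $[-s_0,0]$, for which
\begin{equation}r_\theta(\la)\to0.\label{goal}\end{equation}
Since $H_s$ increases with $s$, the number $N_\al(\la)$ lies between the two corresponding counting functions. So Lemma 4 and (\ref{goal}) prove the theorem.

Let $\Pi$ be the spectral projection of $H_s$ for $I_0$, and put
\[K=\al(H_s-\la),\qquad J=\Pi\,(1+K^2)^{-1/2}.\]
Because $r$ is bounded, an interval of length $1/\al$ in $I_0$ contains $O(\al^{d-1})$ eigenvalues. Hence $\|J\|_2^2=O(\al^{d-1})$.

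\st{Lemma 5} {\it Each of the intervals $[0,s_0]$ and $[-s_0,0]$ contains an $s=s(\al)$ such that $\al\tr J^2Y\le C\al^{d-1}$, with $C$ independent of $\al$.}

\st{Proof} Let $F(0)=0$ and $F'(E)=\al\,\zeta(E)\,\br{\al(E-\la)}^{-2}$, where $\zeta\ge0$ is smooth, supported in $I$ and equal to $1$ on $I_0$. Then $\int F'$ is bounded. Since $r$ is bounded, $\tr F(H_s)$ varies by $O(\al^{d-1})$ for $|s|\le1$. Its derivative is $\tr F'(H_s)Y\ge\al\tr J^2Y$. $\Box$

\medskip
From now on $s$ is one of these values. Let $u_j$ be the orthonormal eigenfunctions in the range of $\Pi$ and $E_j$ the corresponding eigenvalues of $K$. Define
\[e=\Big(\al\sum_j\br{E_j}^{-2}|Au_j|^2\Big)*\br{\,\cdot\,}^{-n_0},\qquad n_0=2d+21,\]
and write $A_s=A+sAmA$. Lemma 5 gives the first of the following estimates, and the second is clear:
\begin{equation}\int m\,e\,dx\le C\al^{d-1},\qquad e(x+y)\le C\br{y}^{n_0}e(x).\label{e1}\end{equation}
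Each $u_j$ is a bounded multiple of $\chi(1+sAm)Au_j$. So $u_j$, $Au_j$ and $A_su_j$ are all bounded pointwise by the convolution of $|Au_j|$ with a rapidly decreasing function. Therefore
\begin{equation}\al\sum_j\br{E_j}^{-2}\big(|u_j|^2+|Au_j|^2+|A_su_j|^2\big)\le C\,e.\label{e2}\end{equation}

Next we show that $J$ has no mass at the boundary and none away from $\Si$. Apply Lemma 2(a) at the two ends of each energy interval of length $1/\al$, and sum with the weights $\br{E}^{-2}$. The region $\rho\le CR_0$ contributes only $O(\al^{d-2})$, by (\ref{e1}) and (\ref{e2}). Letting $R_0\to\infty$ we find that
\begin{equation}\lim_{\eta\to0}\ \limsup_{\al\to\infty}\ \al^{1-d}\,\|1_{\rho\le\eta\al}\,J\|_2^2=0.\label{tight}\end{equation}
Also $(A-\la)J=(H_s-\la)J+(1-\chi)AJ-s\chi AmAJ$. The first and third terms have squared norm $O(\al^{d-2})$, and the second has squared norm $o(\al^{d-1})$ by (\ref{tight}). So if $\gamma\in C_c^\infty(\R^d)$ equals $1$ near $\Si$,
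\begin{equation}\|(1-\gamma(D))J\|_2^2=o(\al^{d-1}).\label{shell}\end{equation}

Write $\Op(b)=b(x/\al,D)$. We use the standard rules for products, adjoints and positivity of such operators, which hold with errors $O(1/\al)$ in norm \cite{Z}. Put $K_0=\al(A-\la)$, and let $q\in C_c^\infty(\La\times\R^d)$. Integration by parts shows that the kernel of $e^{-itK_0}\Op(q)^*$ is negligible away from the rays of duration $t$ issuing from the support of $q$. For small $t$ these rays stay away from $\pa\La$. By Duhamel's formula, if $g$ is a Schwartz function and $\hat g$ is supported in a small interval about $0$, then
\begin{equation}\|(g(K)-g(K_0))\Op(q)^*\|_2=O(\al^{d/2-10}).\label{free}\end{equation}
The permitted interval depends only on the distance from the $x$-support of $q$ to $\pa\La$. Computing the trace with $K_0$ we deduce that
\begin{equation}\al^{1-d}\tr\Op(q)\,g(K)\Op(q)^*\to\int g\,dE\,\int|q|^2\,d\mu.\label{freetr}\end{equation}

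\st{Lemma 6} {\it Let $h$ be a real Schwartz function. Let $\Gamma=\Gamma_\al$ satisfy $0\le\Gamma\le C\,\Pi\,h(K)^2$, and put $\Gamma(t)=e^{-itK}\Gamma e^{itK}$. After passing to a subsequence, there is a function $w(t,x,\xi)\ge0$ on $\R\times\La\times\Si$ such that
\[\al^{1-d}\tr\Gamma(t)\Op(b)\to\int b\,w(t)\,d\mu\]
for every $t$ and every $b$ with compact $x$-support in $\R^d$ that is bounded with all its derivatives. The function $w$ is constant along free flights. It is bounded for $x$ in a compact subset of $\La$, with a bound that depends only on the subset, $C$ and $h$. For almost every $t$, $x\in\pa\La$ and $\xi'\perp\nu(x)$, its boundary values satisfy
\begin{equation}\sum_{v\cdot\nu>0}w(t,x,\xi)=\sum_{v\cdot\nu<0}w(t,x,\xi),\label{kirch}\end{equation}
the sums being over the points $\xi$ of $\Si$ on the line $\xi'+\R\nu(x)$.}

\st{Proof} The trace norms of $\Gamma$ and $[K,\Gamma]$ are $O(\al^{d-1})$. So along a subsequence the limits exist for all $t$, and they are given by positive measures. By (\ref{tight}) and (\ref{shell}) these measures live on $\La\times\Si$ and no mass escapes to infinity. We can majorize $h^2$ by a Schwartz function whose Fourier transform has arbitrarily small support. Then (\ref{freetr}) shows that the measures have locally bounded densities $w(t)$ with respect to $\mu$.

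Let $L=\Op(b)$. Since $\Gamma=\chi\Gamma\chi$,
\begin{equation}{d\over dt}\tr\Gamma(t)L=i\al\tr\Gamma(t)\,\big\{[A,L]+s[AmA,L]-A_s(1-\chi)L+L(1-\chi)A_s\big\}.\label{comm}\end{equation}
Here $i\al[A,L]=\Op(v\cdot\nabla_xb)+O(1/\al)$. If $b\in C_c^\infty(\La\times\R^d)$ the other terms are negligible. Thus $\pa_tw+v\cdot\nabla_xw=0$ in $\La$, and $w$ is constant along free flights. This also defines its boundary values.

To prove (\ref{kirch}), pass to a subsequence along which the images of the measures $\al^{1-d}m\,e\,dx$ under $x\to x/\al$ converge weakly. By (\ref{e1}) the limit $\kappa$ is a finite measure. Let $U_\dl$ be the closed ball of radius $\dl$ about $x_0\in\pa\La$. Almost every $x_0$ is good and satisfies $\kappa(U_\dl)=O(\dl^{d-1})$ as $\dl\to0$. Fix such an $x_0$, with normal $\nu_0$. In $U_{4\dl}$ the boundary is a graph over $\nu_0^\perp$ with Lipschitz constant $\ep(\dl)\to0$.

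Take $b=f(x)\beta(\xi')$. Here $f=f_0((x-x_0)/\dl)$ with $f_0$ smooth and supported in the unit ball. The function $\beta\in C_c^\infty(\nu_0^\perp)$ is supported in the open set of $\xi'$ for which the line $\xi'+\R\nu_0$ is nowhere tangent to $\Si$. Then
\[L=\int_{\nu_0^\perp}\check\beta(y)\,L_y\,dy,\qquad L_yu(x)=f(x/\al)\,u(x+y).\]
We estimate the last three terms of (\ref{comm}). Since $\Gamma(t)\le CJ^2$, the kernels that occur are bounded by means of (\ref{e2}) and the Schwarz inequality.

First, $[AmA,L]=Am[A,L]+[A,L]mA+A[m,L]A$. The first two summands contribute $O(\|J\|_2\|mAJ\|_2)=o(\al^{d-1})$. For the third, let $x\in\al U_\dl$ and $|y|\le\dl\al$. Translation by $y$ moves the nearby boundary by at most $\ep(\dl)|y|$ in the direction $\nu_0$. So $|\rho(x+y)-\rho(x)|\le\ep(\dl)|y|$, and $|m(x+y)-m(x)|\le C\ep(\dl)\br{y}^Cm(x)$. Hence, by (\ref{e1}),
\[\al\,|\tr\Gamma(t)A[m,L_y]A|\le C\ep(\dl)\br{y}^C\int_{\al U_\dl}m\,e\,dx.\]

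The two terms containing $1-\chi$, with $L_y$ in place of $L$, are bounded by $C\br{y}^C\int_{S_y}e\,dx$. Here $S_y$ is the set of $x\in\al U_\dl$ such that exactly one of $x$ and $x+y$ lies in $\Om$. Each line parallel to $\nu_0$ meets $S_y$ within an interval of length $\ep(\dl)|y|$ that ends on $\pa\Om$. By (\ref{e1}) we may compare $e$ on this interval with its mean over a unit interval at the boundary, where $m\ge c$. This gives
\[\int_{S_y}e\,dx\le C\ep(\dl)\br{y}^C\int_{\al U_{3\dl}}m\,e\,dx.\]
For $|y|>\dl\al$ all these terms are at most $C\br{y}^C\al^{d-1}$. As $\check\beta$ decreases rapidly, that range is negligible.

Multiply (\ref{comm}) by $\varphi\in C_c^\infty(\R)$, integrate over $t$, and let $\al\to\infty$. We obtain
\[\Big|\iint(\varphi'\,b+\varphi\;v\cdot\nabla_xb)\,w\,d\mu\,dt\Big|\le C\ep(\dl)\,\kappa(U_{3\dl})=o(\dl^{d-1}).\]
For $\xi\in\Si$ with $\xi'$ in the support of $\beta$, the vector $v(\xi)$ is uniformly transversal to $\pa\La$ near $x_0$. For these $\xi$ every ray near $x_0$ reaches a fixed compact subset of $\La$ in one time direction. So $w$ is bounded there up to the boundary, and Green's formula gives
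\[\int_{\pa\La}f(x)\Big[\int\!\!\int_\Si\varphi(t)\,\beta(\xi')\,w(t,x,\xi)\;{v\cdot\nu(x)\over|v|}\;dS(\xi)\,dt\Big]dS(x)=o(\dl^{d-1}).\]

Consider the bracket with $\varphi(t)\beta(\xi')$ replaced by members of a countable dense family of test functions on $\R\times\Si$. Each of the resulting functions of $x$ is bounded near any good point at which the momenta in its support are transversal. Almost every $x_0$ is a Lebesgue point of all those that are transversal at $x_0$. For such $x_0$, dividing by $\dl^{d-1}$ shows that the bracket itself vanishes at $x=x_0$. Since $|v\cdot\nu_0|\,dS(\xi)/|v|=d\xi'$ on each branch, and almost every line is transversal, this is (\ref{kirch}). $\Box$

\medskip
The lemma has the following consequence. Suppose $w(0)$ vanishes outside a set $Z$, and fix $t>0$. Then
\begin{equation}\begin{array}{c}\mbox{almost every $z$ with $w(t,z)>0$ is the end of}\\ \mbox{a trajectory of duration $t$ that starts in $Z$.}\end{array}\label{supp}\end{equation}
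To see this, follow the trajectory backward from $z$. At each reflection (\ref{kirch}) supplies an arriving branch on which $w>0$. By (H2) we reach time $0$ after finitely many reflections. The exceptional null sets are avoided for almost every $z$, because each step preserves the flux measure.

\st{Proof of (\ref{goal})} Define measures $n_\al$ on $\R$ by
\[\int g\,dn_\al=\al^{1-d}\tr\theta\,\Pi\,g(K)\,\theta.\]
They are uniformly bounded on intervals of length one. Let $n$ be a vague limit of a subsequence. We shall show that
\begin{equation}dn=c_\theta\,dE,\qquad c_\theta=\int\theta^2\,d\mu.\label{flat}\end{equation}
The analogous measures for $K_0$ also tend to $c_\theta\,dE$. So (\ref{flat}) implies that $r_\theta(\la+E/\al)-r_\theta(\la)\to0$ for every $E$. Integrate this against a $g$ as in Lemma 2(c) with $\int g=1$. Parts (b) and (c) of that lemma then give (\ref{goal}).

Choose $t_1>0$ so small that (\ref{free}) holds for $q$ supported over ${\rm supp}\,\theta$ and $\hat g$ supported in $[-6t_1,6t_1]$. Require also that rays of duration $4t_1$ from ${\rm supp}\,\theta$ stay in a compact subset of $\La$. Let $h$ be a strictly positive Schwartz function with $\hat h$ supported in $[-t_1,t_1]$. It suffices to prove that the finite measures $h^2dn$ and $c_\theta h^2dE$ have the same Fourier transform. For $|t|\le4t_1$ this follows from (\ref{shell}) and (\ref{freetr}). For larger $|t|$ the second transform vanishes. So we must show that
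\begin{equation}\int h(E)^2e^{-itE}\,dn(E)=0,\qquad t>4t_1.\label{noreturn}\end{equation}

Let $\gamma$ be as in (\ref{shell}), with $0\le\gamma\le1$. Write $\theta(x)^2\gamma(\xi)^2=\sum q_j^2$, a finite sum in which each real $q_j\in C_c^\infty(\La\times\R^d)$ has support of diameter at most $\dl$. Put $X_j=\Pi\,h(K)\Op(q_j)^*$. By (\ref{shell}), the left side of (\ref{noreturn}) is
\[\lim\ \al^{1-d}\sum_j\tr X_j^*\,e^{-itK}X_j.\]
Let $w_j$ be the density that Lemma 6 attaches to $\Gamma=X_jX_j^*$. For large $\al$ we have $\sum X_jX_j^*\le2\,\Pi\,h(K)^2$. So $\sum w_j$ is bounded on compact sets, and $\al^{1-d}\sum\|X_j\|_2^2$ is bounded, in both cases independently of $\dl$.

Let $Z_j$ be the tube swept out by the support of $q_j$ under free flight for times between $-t_1$ and $t_1$. The operator $(1-\Pi)h(K)$ has norm $O(\al^{-M})$. So by (\ref{free}), $X_j$ may be replaced by $h(K_0)\Op(q_j)^*$, which is a superposition of the operators $e^{i\tau K_0}\Op(q_j)^*$ with $|\tau|\le t_1$. It follows that $w_j(0)$ vanishes outside $Z_j$. It also follows that $\|X_j-\Op(b_j)X_j\|_2^2=o(\al^{d-1})$ if $b_j=1$ near $Z_j$. Take $0\le b_j\le1$, supported in the $\dl$-neighborhood $Z_j'$ of $Z_j$. The Schwarz inequality gives
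\[\Big|\int h^2e^{-itE}\,dn\Big|^2\le C\sum_j\lim\al^{1-d}\,\|\Op(b_j)^*e^{-itK}X_j\|_2^2\le C\sum_j\int_{Z_j'}w_j(t)\,d\mu.\]

By (\ref{supp}) the last sum is at most $C\mu(P_\dl)$. Here $P_\dl$ is the set of $z=(x,\xi)$, in a fixed compact subset of $\La\times\Si$, that end a trajectory of duration $t$ starting within $C\dl$ of the segment
\[\{(x+\tau v(\xi),\xi):\ |\tau|\le2t_1\}.\]
The compact set can be chosen so that these segments lie in $\La\times\Si$.

By (H2) and K\"onig's lemma, almost every $z$ ends only finitely many trajectories of duration $t$. If such a $z$ belongs to every $P_\dl$, then one of those trajectories starts on the segment itself. Then $z$ is periodic, with period $t+\tau>0$. By (H1), $\mu(P_\dl)\to0$ as $\dl\to0$. This proves (\ref{noreturn}), and with it Theorem 2. $\Box$

\head{4. Proof of Theorem 3}

Put ${\cal G}=\{a\ge\la\}$. A line transversal to $\Si=\pa{\cal G}$ that meets it does so in exactly two points, so there is no branching. The map from one reflection to the next preserves the flux measure, which is finite. By Poincar\'e recurrence almost every trajectory, in each time direction, contains infinitely many chords whose duration exceeds some positive number. This is (H2).

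\medskip
(a) Let $h$ be the support function of ${\cal G}$. It is convex, and $\nabla h(-v(\xi))=\xi$ for $\xi\in\Si$. Fix $x_0\in\La$ and a finite sequence of hyperplanes containing faces of $\La$. Consider a trajectory that leaves $x_0$, is reflected in these hyperplanes at $x_1,\dots,x_n$, and returns to $x_{n+1}=x_0$. The reflection law says that $(x_1,\dots,x_n)$ is a critical point of the convex function
\[\sum_{j=0}^nh(x_j-x_{j+1})\]
on the product of the hyperplanes.

Any two critical points are minima. So this function, and hence each of its summands, is affine on the segment joining them. For the first summand this means that $h(y+y')=h(y)+h(y')$, where $y$ and $y'$ are the two values of $x_0-x_1$. Since ${\cal G}$ is strictly convex, the two initial momenta coincide. Thus for each $x_0$ only countably many momenta give trajectories that return to $x_0$, and (H1) follows.

\medskip
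(b) We argue as in \cite{SV}. The body $\La$ is strictly convex, and the billiard map is analytic on the connected manifold $\{(x,\xi)\in\pa\La\times\Si:\ v\cdot\nu<0\}$. If (H1) failed, the $n$th iterate of this map would be the identity for some $n$. Let $(x,\xi)$ tend to a pair $(x_*,\xi_*)$ with $v\cdot\nu=0$. By the strict convexity of $\La$ and ${\cal G}$, the next $n$ reflection points tend to $x_*$ and the next $n$ momenta tend to $\xi_*$. All the velocities are then close to $v(\xi_*)$, so the path cannot close.

\medskip
(c) Let $p_n(\La)$ be the $\mu$-measure of the set of points on periodic trajectories with at most $n$ reflections. Suppose convex bodies $\La_j$ tend to $\La$. For almost every $z\in\La\times\Si$, the first $n+1$ reflections of the trajectory from $z$ in $\La$ are transversal and occur at good points. The corresponding reflection points, normals and momenta for $\La_j$ then converge to those for $\La$. If $z$ is periodic with at most $n$ reflections for infinitely many $\La_j$, it is so for $\La$. By Fatou's lemma $p_n$ is upper semicontinuous. By (a) it vanishes on the convex polytopes, which are dense. So the sets $\{p_n<1/j\}$ are open and dense, and (H1) holds on their intersection. $\Box$

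\head{5. Proof of Theorem 4}

Take $I_0$ inside the given open interval. Let $\zeta$ be smooth, supported in $I_0$, and equal to $1$ near the compact subinterval. Take $s=0$ and $f_z$ as in (\ref{split}). Splitting $\log(1-E/z)$ as we did there, we find that
\[\al^{1-d}\Big[\log\det(I-W_\al/z)-\Big({\al\over2\pi}\Big)^d|\La|\int\log(1-a/z)\,d\xi\Big]\]
equals
\[\int{\zeta(E)\,r(E)\over E-z}\,dE+\al^{1-d}\tr\,[f_z(W_\al)-\chi f_z(A)\chi].\]
Let $z\to\la+i0$ and take real parts. By Lemma 1 the second term converges to $\cB(f_\la)$, uniformly in $\la$. The first term becomes a constant multiple of the Hilbert transform of $\zeta r$. By Theorems 1 and 2, $\zeta r\to\zeta B$ boundedly and almost everywhere, and so in every $L^p$ with $p<\infty$. The Hilbert transform is bounded on $L^p$ for $1<p<\infty$. Comparing with (\ref{split}) gives the theorem. $\Box$

\head{6. Comparison with the formula of \cite{W3}}

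When $d=1$ every trajectory is periodic, and the analogues of Theorems 2 and 4 fail. For a real symbol with simple zeros at $\pm p$, Theorem 3 of \cite{W3} gives the determinant as a Kac-Achieser expression multiplied by $1-c\,e^{2i\al p}$, where $|c|=1$. The argument of this factor is a sawtooth function of mean zero. It corresponds to the term $r_\theta$, which survives.

The kernel $e^{-|x|}$ on $(0,\al)$, although not smooth, gives a check on the constant. Here $a=2/(1+\xi^2)$, and for $\la=2/(1+p^2)$ the eigenvalue equation gives
\[N_\al(\la)=\Big\lfloor{\al p+2\arctan p\over\pi}\Big\rfloor .\]
The mean of $N_\al(\la)-\al p/\pi$ is therefore $(2/\pi)\arctan p-1/2$. On the other hand $e^{\cE(z)}=(1+\kappa)^2/4\kappa$ with $\kappa^2=1-2/z$, and $\kappa\to ip$ as $z\to\la+i0$. So ${\rm Im}\,\cE(\la+i0)/\pi$ has the same value, in agreement with Theorem 1.

\begin{thebibliography}{99}

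\bibitem{BW} E. L. Basor and H. Widom, {\it Wiener-Hopf determinants with Fisher-Hartwig symbols}, arXiv: math/0205198.

\bibitem{DG} J. J. Duistermaat and V. Guillemin, {\it The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. {\bf 29} (1975) 39--79.

\bibitem{FG} R. L. Frank and L. Geisinger, {\it Refined semiclassical asymptotics for fractional powers of the Laplace operator}, J. Reine Angew. Math. {\bf 712} (2016) 1--37.

\bibitem{FL} R. L. Frank and S. Larson, {\it Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025).

\bibitem{GL} P. G\'erard and \'E. Leichtnam, {\it Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. {\bf 71} (1993) 559--607.

\bibitem{HW} P. Hartman and A. Wintner, {\it The spectra of Toeplitz's matrices}, Amer. J. Math. {\bf 76} (1954) 867--882.

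\bibitem{I1} V. Ivrii, {\it Second term of the spectral asymptotic expansion of the Laplace-Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. {\bf 14} (1980) 98--106.

\bibitem{I2} V. Ivrii, Microlocal Analysis and Precise Spectral Asymptotics, Springer-Verlag Berlin (1998).

\bibitem{I3} V. Ivrii, {\it Spectral asymptotics for fractional Laplacians}, Contemp. Math. {\bf 734} (2019).

\bibitem{K} M. Kac, {\it Toeplitz matrices, translation kernels and a related problem in probability theory}, Duke Math. J. {\bf 21} (1954) 501--509.

\bibitem{Ko} K. K. Kozlowski, {\it Truncated Wiener-Hopf operators with Fisher-Hartwig singularities}, arXiv: 0805.3902.

\bibitem{KL} A. Kulikov and M. Dam Larsen, {\it Sharp estimates for eigenvalues of localization operators with applications to area laws}, arXiv: 2603.23832.

\bibitem{LS} A. Laptev and Yu. Safarov, {\it Szeg\H o type limit theorems}, J. Funct. Anal. {\bf 138} (1996) 544--559.

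\bibitem{M} R. B. Melrose, {\it Weyl's conjecture for manifolds with concave boundary}, Proc. Sympos. Pure Math. {\bf 36} (1980) 257--274.

\bibitem{SV} Yu. Safarov and D. Vassiliev, The Asymptotic Distribution of Eigenvalues of Partial Differential Operators, Transl. Math. Monog. 155, Amer. Math. Soc. (1997).

\bibitem{Se} R. Seeley, {\it A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. {\bf 29} (1978) 244--269.

\bibitem{S1} A. V. Sobolev, {\it Pseudo-differential operators with discontinuous symbols: Widom's conjecture}, Mem. Amer. Math. Soc. {\bf 222} (2013).

\bibitem{S2} A. V. Sobolev, {\it On the Szeg\H o formulas for truncated Wiener-Hopf operators}, J. Math. Anal. Appl. (2019).

\bibitem{We} F. Wegner, {\it Bounds on the density of states in disordered systems}, Z. Phys. B {\bf 44} (1981) 9--15.

\bibitem{W1} H. Widom, {\it A theorem on translation kernels in $n$ dimensions}, Trans. Amer. Math. Soc. {\bf 94} (1960) 170--180.

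\bibitem{W2} H. Widom, Asymptotic Expansions for Pseudodifferential Operators on Bounded Domains, Lecture Notes in Math. 1152, Springer-Verlag Berlin (1985).

\bibitem{W3} H. Widom, {\it On the inverse and determinant of certain truncated Wiener-Hopf operators}, arXiv: math/0605076.

\bibitem{Z} M. Zworski, Semiclassical Analysis, Grad. Stud. Math. 138, Amer. Math. Soc. (2012).

\end{thebibliography}
\end{document}
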